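\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\BZ}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bU}{\mathbb U}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Ohm's law and the Bloch--Boltzmann equation\\ for electrons in a periodic crystal coupled to phonons}
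\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a gas of electrons at positive density in a tight-binding crystal, coupled with strength $\lambda$ to a phonon field and driven by a uniform electric field $\lambda^2E$. We prove that, as $\lambda\to0$, the many-body Schr\"odinger dynamics reduces on the time scale $\lambda^{-2}$ to the nonlinear Bloch--Boltzmann equation with Pauli blocking. This holds for every $E$ and on arbitrarily long kinetic time intervals. At positive temperature the limiting current relaxes to a steady value, which obeys Ohm's law with a finite and positive conductivity. The assumptions cover a two-dimensional metal on the surface of a three-dimensional harmonic crystal. The proof uses no expansion in collision histories.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the current carried by spinless electrons, at positive density, in a $d$-dimensional crystal with tight-binding Hamiltonian $H$. At time $0$ the electrons are exposed to a uniform electric field $\varepsilon\in\R^d$ and coupled to lattice vibrations. In units where $\hbar=1$ and the charge is $-1$, the total Hamiltonian is formally
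\begin{equation}\label{eq:model}
d\Gamma(H+\varepsilon\cdot x)+H_{\rm ph}+\lambda\sum_\xi n_\xi\,\varphi_\xi .
\end{equation}
Here $n_\xi$ is the occupation number of the orbital $\xi$, and $\varphi_\xi$ is a free Bose field with Hamiltonian $H_{\rm ph}$.

The case $\lambda=0$ was analyzed by Canc\`es, Fermanian Kammerer, Levitt and Siraj-Dine \cite{CFLS}. In a metal the current then grows linearly and later oscillates, so that there is no finite conductivity. These authors point out that Ohm's law must come from collisions. They also explain that linear response should be justified by taking the van Hove limit with the field switched on, and only afterwards letting the field vanish. They leave both questions open.

We carry out this programme for \eqref{eq:model}, with $\varepsilon=\lambda^2E$ and $t=\tau/\lambda^2$. Theorems~\ref{thm:kinetic} and~\ref{thm:ohm} can be summarized as follows.
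\begin{itemize}
\item As $\lambda\to0$, the occupation of the Bloch states converges to the solution of the equation written down by Bloch \cite{Bloch}, including the Pauli factors $F(1-F')$. Neither $E$ nor $\tau$ has to be small, and the initial state may be the Fermi sea.
\item For thermal phonons satisfying an irreducibility condition, the limiting current converges exponentially fast in $\tau$ to a steady value $J(E)$. In particular, Bloch oscillations are damped.
\item For small fields, $J(E)=\sigma E+o(|E|)$ with an explicit finite and positive tensor $\sigma$. The physical conductivity is $\sigma/\lambda^2$.
\end{itemize}

Justifications of linear response for extended systems mostly concern insulators, with a spectral gap \cite{Teufel,WMMMT} or a mobility gap \cite{DEF}. There the current does not dissipate. For conductors, dissipation is often postulated through a relaxation time \cite{BES}. It has been derived from Hamiltonian dynamics for confined systems \cite{Davies} and for a single particle in a random potential \cite{EY}. The works closest to ours also treat a single particle. Erd\H os \cite{Erdos} obtained the linear Boltzmann equation for an electron in a phonon field. De Roeck, Fr\"ohlich and Schnelli \cite{DFS} obtained a drift and the Einstein relation for a particle coupled to an independent reservoir at each site, even at fixed small coupling.

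At positive density the phonons make the electrons interact, and the kinetic equation is nonlinear. The difficulty is to show that the state stays quasi-free in a suitable sense. For weakly interacting fermions this property is assumed in \cite{ESY}, and the perturbation series is studied in \cite{BCEP,LS}. Long-time derivations of nonlinear kinetic equations have been achieved for classical waves and hard spheres \cite{DH,DHM}, by elaborate diagrammatic expansions. To our knowledge, Theorem~\ref{thm:kinetic} is the first derivation, for all kinetic times, of a Boltzmann equation with Pauli blocking for a Hamiltonian electron--phonon system at positive density.

Our results have limits. The coupling tends to zero before $\tau\to\infty$, and we say nothing about infinite times at fixed $\lambda$. There is no direct electron--electron interaction. Finally, the phonons must be able to carry energy away from the electrons (Assumption~\ref{ass:phonons}). This excludes undamped phonons confined to the same lattice as the electrons.

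The proof has three ingredients. First, translation invariance gives a master equation for products of fermion fields, with an error that does not grow as the fields spread. Second, the non-Gaussian part of the collision term contains a cubic, hence odd, operator. Its time average is controlled by an \emph{anticommutator}, which in turn is controlled by the macroscopic fluctuations of quadratic observables. This holds without any clustering assumption on the state. Third, these fluctuations satisfy a closed Gr\"onwall inequality, and therefore vanish at all kinetic times.

The second step plays the role of the Boltzmann--Gibbs principle for stochastic particle systems \cite{KL}. That free evolution makes clustering states quasi-free goes back to Lanford and Robinson \cite{LR}; see also \cite{Gluza}. The corresponding closure for weakly open systems is used heuristically in \cite{LLR}.

Section~\ref{sec:results} states the results and Section~\ref{sec:examples} gives examples. The three steps above occupy Sections~\ref{sec:master}, \ref{sec:average} and~\ref{sec:chaos}. The theorems are proved in Sections~\ref{sec:limit} and~\ref{sec:ohm}. An appendix contains a dispersive estimate.

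\section{Main results: electrical current in the presence of phonons}\label{sec:results}

\subsection{Notation}

The Brillouin zone $\BZ=\R^d/2\pi\Z^d$ carries its normalized measure, and $\widehat g(k)=\sum_xg(x)e^{-ik\cdot x}$. Orbitals are labelled by $\xi=(x,\mu)\in\Z^d\times\{1,\dots,M\}$. The operator $H$ on $\ell^2(\Z^d;\C^M)$ is self-adjoint, translation invariant and of finite range, with Bloch fibers $H_k$.

We write $p=(n,k)\in\cX=\{1,\dots,M\}\times\BZ$ and $dp=\sum_n dk$. The $n$-th eigenvalue of $H_k$ is $e(p)$. It is Lipschitz in $k$. A normalized eigenvector is $u(p)\in\C^M$, and $P(p)$ is the projector onto it.

\begin{assumption}[bands]\label{ass:bands}
The operator $H$ has no eigenvalue, that is, no flat band. The set $\mathcal Z$ of those $k$ for which $H_k$ has a multiple eigenvalue has zero $(d-1)$-dimensional Hausdorff measure.
\end{assumption}

Every non-constant single band is allowed, and so are Dirac points for $d=2$.

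The phonons are in a centered quasi-free state, described by the covariance
\[
\langle\varphi_{x,\mu}(t)\varphi_{x',\mu'}(t')\rangle=C_{(x,\mu),(x',\mu')}(t-t')=\int_\BZ e^{iq\cdot(x-x')}\widehat C_{\mu\mu'}(q,t-t')\,dq .
\]

\begin{assumption}[phonons]\label{ass:phonons}
The matrix function $\widehat C$ is continuous, $\widehat C(q,-t)=\widehat C(q,t)^*$, and
\[
\|C\|_*:=\int_0^\infty\sup_q\|\widehat C(q,t)\|\,dt<\infty,\qquad S(q,\omega):=\int_\R e^{i\omega t}\widehat C(q,t)\,dt\ge0 .
\]
\end{assumption}

\subsection{Definition of the current}

We begin on the torus $(\Z/L\Z)^d$, where integrals over $\BZ$ become Riemann sums. By positivity of $S$, there are vectors $z_{\xi,t}$ in a Hilbert space with $\langle z_{\xi,t},z_{\xi',t'}\rangle=C_{\xi\xi'}(t-t')$. On the bosonic Fock space over their span we set $b_\xi(t)=b(z_{\xi,t})$ and $\varphi_\xi(t)=b_\xi(t)+b_\xi(t)^*$. The phonon state is the vacuum. For thermal phonons this is the Araki--Woods representation \cite{AW}.

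As in \cite{CFLS}, we put the field in a vector potential, and let $H(t)$ have fibers $H_{k-\lambda^2Et}$. In the interaction picture for the phonons, \eqref{eq:model} becomes
\[
\mathbb H(t)=d\Gamma(H(t))+\lambda\sum_\xi n_\xi\varphi_\xi(t),\qquad n_\xi=a_\xi^*a_\xi .
\]
Its propagator $\bU(t,t')$ is given by the Dyson series, which converges on vectors with finitely many phonons.

Initially the electrons are independent of the phonons. They are in the gauge-invariant quasi-free state with density matrix $F_{\rm in}(H)$, where $F_{\rm in}:\R\to[0,1]$ is piecewise continuous. The Fermi sea corresponds to the indicator function of $(-\infty,\mu_{\rm F}]$.

Expectations of local electronic observables are Lipschitz in $t$, uniformly in $L$, by \eqref{eq:free} below. They therefore converge along a subsequence $L\to\infty$, locally uniformly in $t$. For each $\lambda$ we fix any such limit $\rho_t$; the results hold for every choice. It is a translation- and gauge-invariant state on the algebra of canonical anticommutation relations. Its density matrix is defined by $\rho_t(a^*(f)a(g))=\langle g,\gamma_tf\rangle$, and has fibers $0\le\gamma_{t,k}\le1$. The current per unit cell is
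\[
j^\lambda(t)=-\int_\BZ\Tr\big(\nabla H_{k-\lambda^2Et}\,\gamma_{t,k}\big)\,dk .
\]

\subsection{The Bloch--Boltzmann equation}

The rate of the transition $p\to p'$ is given by the golden rule:
\begin{equation}\label{eq:W}
W(p,p')=\big\langle y,S\big(k-k',e(p)-e(p')\big)y\big\rangle,\qquad y_\mu=\overline{u_\mu(p')}\,u_\mu(p).
\end{equation}
Writing $F=F(p)$ and $F'=F(p')$, the kinetic equation is
\begin{equation}\label{eq:BB}
\partial_\tau F-E\cdot\nabla_kF=Q(F):=\int_\cX\Big(W(p',p)F'(1-F)-W(p,p')F(1-F')\Big)dp',
\end{equation}
with $F(0,p)=F_{\rm in}(e(p))$. We understand it in integrated form along the characteristics $k-E\tau$. Since $W$ is bounded and non-negative, Picard iteration gives a unique global solution with $0\le F\le1$. The density $\varrho=\int F\,dp$ is conserved. We set $j(\tau)=-\int\nabla e\,F(\tau)\,dp$.

The next assumption is needed only for Ohm's law.

\begin{assumption}[thermal and irreducible scattering]\label{ass:thermal}
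For some $\beta\in(0,\infty)$, the KMS relation $S(q,\omega)=e^{\beta\omega}S(-q,-\omega)^{\mathsf T}$ holds. Moreover $W\ge W_0$ almost everywhere, where $W_0\ge0$ is continuous and symmetric on $\cX\times\cX$, and any two points of $\cX$ are joined by a finite chain with $W_0(p_i,p_{i+1})>0$.
\end{assumption}

For $0<\varrho<M$, let $F_\beta=(1+e^{\beta(e-\mu_\beta)})^{-1}$ be the Fermi--Dirac distribution of density $\varrho$, and let $\nu=F_\beta(1-F_\beta)$. The KMS relation makes $\mathcal K(p,p')=W(p,p')F_\beta(p)(1-F_\beta(p'))$ symmetric. On $L^2(\cX)$ we define
\[
(\mathcal L\phi)(p)=\int_\cX\mathcal K(p,p')\big(\phi(p)-\phi(p')\big)\,dp' .
\]

\subsection{Main results: the current}

\begin{theorem}[kinetic limit]\label{thm:kinetic}
Under Assumptions~\ref{ass:bands} and~\ref{ass:phonons}, for every $E\in\R^d$ and every $\tau_*<\infty$,
\[
\lim_{\lambda\to0}\ \sup_{0\le\tau\le\tau_*}\int_\BZ\Big\|\gamma_{\tau/\lambda^2,\,k+E\tau}-\sum_nF(\tau,n,k)P(n,k)\Big\|\,dk=0 .
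\]
In particular, $j^\lambda(\tau/\lambda^2)\to j(\tau)$ uniformly on $[0,\tau_*]$.
\end{theorem}

\begin{theorem}[Ohm's law]\label{thm:ohm}
Suppose also that Assumption~\ref{ass:thermal} holds and that $0<\varrho<M$.
\begin{enumerate}
\item For every $E$, equation \eqref{eq:BB} has a unique stationary solution $0\le F_E\le1$ of density $\varrho$. The limit
\[
J(E)=\lim_{\tau\to\infty}\lim_{\lambda\to0}j^\lambda(\tau/\lambda^2)=-\int_\cX\nabla e\,F_E\,dp
\]
exists and is approached exponentially fast in $\tau$.
\item The operator $\mathcal L$ is positive and boundedly invertible on the orthogonal complement of the constants. As $E\to0$,
\begin{equation}\label{eq:ohm}
J(E)=\sigma E+o(|E|),\qquad \sigma_{il}=\beta\big\langle\nu\,\partial_ie,\ \mathcal L^{-1}(\nu\,\partial_le)\big\rangle .
\end{equation}
The matrix $\sigma$ is symmetric, and $E\cdot\sigma E>0$ unless all bands are constant in the direction $E$.
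\item The power supplied by the field equals the energy lost in collisions: $E\cdot J(E)=-\int e\,Q(F_E)\,dp$. In particular, the longitudinal current is $O(1/|E|)$ as $|E|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
Formula \eqref{eq:ohm} is the conductivity of Boltzmann transport theory \cite{Ziman}. Replacing $\mathcal L$ by $\nu/\tau_0$ and letting $\beta\to\infty$ gives $\tau_0D$, with $D$ the Drude weight computed in \cite{CFLS}. In \eqref{eq:ohm} no relaxation time is postulated.
\end{remark}

\section{Examples}\label{sec:examples}

\paragraph{A metal on a harmonic substrate.}
Take $M=1$ and a non-constant band $e$. Let the phonons be those of the harmonic crystal on $\Z^d\times\{1,2,\dots\}$ with force matrix $m^2-\Delta$, where $m>0$, and with a Dirichlet condition on the layer $0$. Let $\varphi_x$ be the displacement of the surface atom $(x,1)$. The physical case is $d=2$. With
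\[
\Omega^2=m^2+4\sum_i\sin^2(q_i/2)+4\sin^2(\theta/2),\qquad n_\beta=(e^{\beta\Omega}-1)^{-1},
\]
the thermal covariance is
\[
\widehat C(q,t)=\frac1\pi\int_0^\pi\frac{\sin^2\theta}{\Omega}\Big((1+n_\beta)e^{-i\Omega t}+n_\beta e^{i\Omega t}\Big)d\theta .
\]
We have $\partial_\theta\Omega=\sin\theta/\Omega$, and the critical points $0$ and $\pi$ are uniformly non-degenerate. One integration by parts followed by van der Corput's lemma gives $\sup_q|\widehat C(q,t)|=O(|t|^{-3/2})$. Thus Assumption~\ref{ass:phonons} holds.

The function $S$ is positive exactly when $\Omega(q,0)<|\omega|<\Omega(q,\pi)$. Let $W_0(k,k')=\min(W(k,k'),W(k',k))$, and suppose that the electronic bandwidth exceeds $2\max\Omega$. For each $k$, the function
\[
k'\mapsto|e(k)-e(k')|-\Omega(k-k',\pi/2)
\]
changes sign. Hence $W_0(k,k')>0$ for some $k'$. By continuity, all points near $k$ are linked to this $k'$. The classes of mutually linked points are therefore open, and there is only one because $\BZ$ is connected. So Assumption~\ref{ass:thermal} holds too.

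\paragraph{Local reservoirs.}
Attach an independent reservoir to each orbital, as in \cite{DFS}. Then $S(q,\omega)=S_0(\omega)\,\mathrm{Id}$, for instance with $S_0(\omega)=\omega e^{-\omega^2}/(1-e^{-\beta\omega})$. For one band, $W=S_0(e-e')$. For nearest-neighbour graphene, $|u_\mu|^2=1/2$ and $W=S_0(e-e')/2$. In both cases $W$ is bounded below, and all the assumptions hold.

\section{Elimination of the phonons}\label{sec:master}

For $f=(f_+,f_-)\in\ell^1(\Z^d;\C^{2M})$, let
\[
\psi(f)=\sum_\xi\big(f_+(\xi)a_\xi^*+f_-(\xi)a_\xi\big).
\]
Then $\{\psi(f)^*,\psi(g)\}=\langle f,g\rangle$ and $\|\psi(f)\|\le\sqrt2\|f\|_2$. Our test functions are
\[
\cA=\{f\in\ell^1(\Z^d;\C^{2M}):\ \|\widehat f\|_\infty\le1\}.
\]
They satisfy $\|f\|_2\le1$. A \emph{monomial} is a product of at most four fields $\psi(f)$ with $f\in\cA$. The adjoint of a monomial is a monomial.

Let $\cU(t,t')$ be the propagator of $H(t)$. It acts on pairs $f$ as $\cU\oplus\overline{\cU}$. This is a smooth unitary Fourier multiplier, so it preserves $\cA$ for all times. Let $\alpha_{t,t'}$ be the automorphism $\psi(f)\mapsto\psi(\cU(t,t')f)$.

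Translations of functions and of observables are denoted by $T_x$. For a scalar $w\in\ell^1$ we put $A_w=\sum_xw(x)T_xA$. If $V_x$ is a unitary representation of the translations, the spectral theorem gives
\begin{equation}\label{eq:T}
\Big\|\sum_xw(x)V_x\Phi\Big\|\le\|\widehat w\|_\infty\|\Phi\| .
\end{equation}
In particular, $\rho_t(A_w^*A_w)\le\|\widehat w\|_\infty^2\,\rho_t(A^*A)$.

Let $C'$ be obtained from $C$ by taking a Fej\'er mean in $q$ and applying a continuous cutoff in time with values in $[0,1]$. Then $C'$ has finite range in space, vanishes for times larger than some $s_0$, and satisfies $\|C'\|_*\le\|C\|_*$. The error $\|C-C'\|_*$ can be made arbitrarily small.

\emph{Constants denoted by $c$ depend only on $H$, $E$ and $C$. Those denoted by $c'$ may also depend on $C'$.} We take $0<\lambda\le1$ and define
\[
K_\xi=\int_0^\infty\sum_{\xi'}C'_{\xi\xi'}(s)\,\alpha_{t,t-s}(n_{\xi'})\,ds,\qquad
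\cD_tA=\sum_\xi\Big([n_\xi,A]K_\xi-K_\xi^*[n_\xi,A]\Big).
\]
The map $\cD_t$ commutes with translations and with taking adjoints.

\begin{proposition}\label{prop:master}
Let $O,O'$ be monomials, let $O_t=\alpha_{t,t'}O$, and let $\|\widehat w\|_\infty\le1$. For $t,t'\ge0$,
\begin{equation}\label{eq:window}
\big|\rho_t\big(\alpha_{t,t'}(O\,O'_w)\big)-\rho_{t'}(O\,O'_w)\big|\le c\lambda|t-t'| .
\end{equation}
Moreover $t\mapsto\rho_t(O_t)$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{eq:master}
\Big|\frac d{dt}\rho_t(O_t)-\lambda^2\rho_t(\cD_tO_t)\Big|\le c\lambda^2\big(\|C-C'\|_*+\lambda s_0+\mathbf 1_{t<s_0}\big).
\end{equation}
\end{proposition}

\begin{proof}
We work on the torus, with periodized test functions. Represent the initial electronic state by its square root in the space of Hilbert--Schmidt operators. The total state is then a unit vector $\Psi_t=\bU(t,0)\Psi_0$. Translations act by unitaries $V_x$ which commute with $\bU$ and fix $\Psi_t$.

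We first claim that, for any family of vectors of the form $\Phi_{(x,\mu)}=V_x\Phi_\mu$,
\begin{equation}\label{eq:basic}
\Big\|\sum_\xi[n_\xi,O]\Phi_\xi\Big\|\le c\max_\mu\|\Phi_\mu\| .
\end{equation}
Indeed, $[n_\xi,O]$ is a sum of products in which one factor $\psi(f)$ of $O$ is replaced by
\begin{equation}\label{eq:comm}
[n_\xi,\psi(f)]=f_+(\xi)a_\xi^*-f_-(\xi)a_\xi .
\end{equation}
Move this factor to the right end. What then stands to the right of the remaining fields is a sum of vectors $\sum_xf_\pm(x,\mu)V_x(a^\#_{(0,\mu)}\Phi_\mu)$, which are bounded by \eqref{eq:T}. Each anticommutator produced on the way carries a weight $|f(x)||g(x)|$, with $g$ the argument of another factor. These weights have sum at most $1$. This proves \eqref{eq:basic}.

Next, $b_\xi(t)\Psi_0=0$ and $[b_\xi(t),\varphi_{\xi'}(t')]=C_{\xi\xi'}(t-t')$. Differentiating $\bU(t,t')b_\xi(t)\Psi_{t'}$ in $t'$ gives the pull-through formula
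\begin{equation}\label{eq:pull}
b_\xi(t)\Psi_t=-i\lambda\int_0^t\sum_{\xi'}C_{\xi\xi'}(s)\,\bU(t,t-s)\,n_{\xi'}\Psi_{t-s}\,ds .
\end{equation}
By \eqref{eq:T}, $\|b_\xi(t)\Psi_t\|\le c\lambda$. Hence $\|\varphi_\xi(t)\Psi_t\|\le c$ for all $t$. Since
\[
\frac d{dt}\,\bU(0,t)O_t\Psi_t=i\lambda\,\bU(0,t)\sum_\xi[n_\xi,O_t]\varphi_\xi(t)\Psi_t,
\]
the bound \eqref{eq:basic} yields
\begin{equation}\label{eq:free}
\|O_t\Psi_t-\bU(t,t')O\Psi_{t'}\|\le c\lambda|t-t'| .
\end{equation}
By \eqref{eq:T}, the same estimate holds for $O'_w$. Taking the scalar product of the estimates for $O^*$ and $O'_w$ proves \eqref{eq:window}.

In \eqref{eq:pull}, replace $C$ by $C'$ and apply \eqref{eq:free} to $n_{\xi'}$. Using \eqref{eq:T} for the errors, we get
\[
b_\xi(t)\Psi_t=-i\lambda\big(K_\xi\Psi_t+\Phi_\xi\big),\qquad\|\Phi_\xi\|\le c\big(\|C-C'\|_*+\lambda s_0+\mathbf 1_{t<s_0}\big),
\]
with $\Phi_{(x,\mu)}=V_x\Phi_{(0,\mu)}$. Insert this into
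\[
\frac d{dt}\langle\Psi_t,O_t\Psi_t\rangle=i\lambda\sum_\xi\Big(\langle\Psi_t,[n_\xi,O_t]b_\xi(t)\Psi_t\rangle+\langle b_\xi(t)\Psi_t,[n_\xi,O_t]\Psi_t\rangle\Big).
\]
The terms containing $K_\xi$ give $\lambda^2\langle\Psi_t,\cD_tO_t\Psi_t\rangle$. The others are bounded by \eqref{eq:basic}, applied to $O_t$ and $O_t^*$.

All constants are independent of $L$. The observables involved are absolutely convergent series of local ones, uniformly for bounded times. Therefore \eqref{eq:window} and the integrated form of \eqref{eq:master} pass to the limit $L\to\infty$.
\end{proof}

\section{Averaging along the free dynamics}\label{sec:average}

\subsection{Macroscopic fluctuations}

Let $\Cov_t(A,B)=\rho_t(A^*B)-\overline{\rho_t(A)}\rho_t(B)$ and $\Var_t(A)=\Cov_t(A,A)$. By translation invariance,
\[
\Cov_t(A,T_xB)=\int_\BZ e^{-iq\cdot x}\,m_{A,B}(dq)
\]
for a measure $m_{A,B}$ of total variation at most $\|A\|\|B\|$.

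A \emph{weight} is a continuous function $\chi:\BZ\to[0,1]$. Put $|A|_{t,\chi}^2=\int\chi\,dm_{A,A}$. This is a translation-invariant Hilbertian seminorm which vanishes on constants. It satisfies
\[
|A_w|_{t,\chi}\le\|\widehat w\|_\infty|A|_{t,\chi},\qquad \Var_t(A_w)=|A|^2_{t,|\widehat w|^2}\quad\text{if }\|\widehat w\|_\infty\le1 .
\]
We define
\begin{gather*}
N_\lambda(\tau,\chi)=\sup\big\{|\psi(f)\psi(g)|_{t,\chi}^2:\ f,g\in\cA,\ 0\le t\le\tau/\lambda^2\big\},\\
v_\eta(\tau)=\sup_{\int\chi\le\eta}\ \limsup_{\lambda\to0}N_\lambda(\tau,\chi),\qquad v(\tau)=\lim_{\eta\downarrow0}v_\eta(\tau).
\end{gather*}
Thus $v(\tau)$ measures how much of the fluctuation of a quadratic observable can concentrate on a small set of wave vectors. We have
\begin{equation}\label{eq:Lip}
N_\lambda\le4,\qquad|N_\lambda(\tau,\chi)-N_\lambda(\tau,\chi')|\le4\|\chi-\chi'\|_\infty .
\end{equation}

\subsection{Structure of the collision term}

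For fields $\psi_1,\psi_2,\psi_3$, the Wick products with respect to $\rho_t$ are
\begin{align*}
\wick{\psi_1\psi_2}&=\psi_1\psi_2-\rho_t(\psi_1\psi_2),\\
\wick{\psi_1\psi_2\psi_3}&=\psi_1\psi_2\psi_3-\rho_t(\psi_1\psi_2)\psi_3+\rho_t(\psi_1\psi_3)\psi_2-\rho_t(\psi_2\psi_3)\psi_1 .
\end{align*}
Both are antisymmetric in their arguments.

Let $g\in\cA$. By \eqref{eq:comm}, $\cD_t\psi(g)$ is the integral over $s\in[0,s_0]$ of a sum of $4M^2$ terms
\begin{equation}\label{eq:cubic}
\sum_{x,y}\zeta(x)\,\kappa(x-y)\,\psi^1_x\psi^2_y\psi^3_y,\qquad\psi^j_x=\psi(T_xh_j),
\end{equation}
where the factor $\psi^1_x$ may also stand last. The ingredients are as follows.
\begin{itemize}
\item $\zeta$ is a component of $g$, so $\|\widehat\zeta\|_\infty\le1$.
\item $\kappa$ is an entry of $C'(s)$, up to sign and conjugation. It has finite support, and $\int\|\widehat\kappa\|_\infty ds\le\|C\|_*$.
\item $h_1$ is a canonical basis vector at the origin, and $h_2,h_3$ are images of such vectors under $\cU(t,t-s)$. So $h_j\in\cA$, and each family $(T_xh_j)_x$ is orthonormal.
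\end{itemize}
Let $Z_t(g)$ be obtained from $\cD_t\psi(g)$ by Wick ordering every term \eqref{eq:cubic}.

A direct computation gives, for all $A$ and $B$,
\begin{equation}\label{eq:carre}
\mathcal C_t(A,B):=\cD_t(AB)-(\cD_tA)B-A\,\cD_tB=\sum_\xi\Big([n_\xi,A][B,K_\xi]+[A,K_\xi^*][n_\xi,B]\Big).
\end{equation}

\begin{lemma}\label{lem:structure}
For $f,g\in\cA$ and $t\le\tau/\lambda^2$,
\[
\cD_t(\psi(f)\psi(g))=\psi(f)Z_t(g)-\psi(g)Z_t(f)+R,
\]
where $R$ has degree at most two in the fields and $|R|_{t,\chi}^2\le cN_\lambda(\tau,\chi)$ for every weight $\chi$.
\end{lemma}

\begin{proof}
We first show that $\cD_t\psi(g)-Z_t(g)=\psi(g')$ with $g'\in c\cA$. Contracting $\psi^2_y$ with $\psi^3_y$ in \eqref{eq:cubic} multiplies $\widehat\zeta$ by a number bounded by $2|\widehat\kappa(0)|$. Contracting $\psi^1_x$ with $\psi^j_y$ produces a function $r(x-y)$, with $\|r\|_2\le2$ by orthonormality. It convolves $\zeta$ with a reflection of $\kappa r$, and $\|\kappa r\|_1\le2\|\kappa\|_2\le2\|\widehat\kappa\|_\infty$. Integration in $s$ proves the claim.

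By \eqref{eq:carre},
\[
R=\psi(f')\psi(g)+\psi(f)\psi(g')+\{Z_t(f),\psi(g)\}+\mathcal C_t(\psi(f),\psi(g)).
\]
The first two terms satisfy the required bound. Up to constants, the last two are integrals over $s$ of boundedly many terms of the types
\[
\sum_{x,y}\zeta(x)\zeta'(x)\kappa(x-y)\psi^2_y\psi^3_y,\qquad\sum_{x,y}\zeta(x)\kappa(x-y)\zeta'(y)\psi^1_x\psi^j_y,
\]
with $\|\widehat\zeta\|_\infty,\|\widehat{\zeta'}\|_\infty\le1$. The first is $(\psi^2_0\psi^3_0)_w$ with $\|\widehat w\|_\infty\le\|\zeta\zeta'\|_1\|\widehat\kappa\|_\infty\le\|\widehat\kappa\|_\infty$. The second equals
\[
\int_\BZ\widehat\kappa(q)\,\psi\Big(\sum_x\zeta(x)e^{iq\cdot x}T_xh_1\Big)\,\psi\Big(\sum_y\zeta'(y)e^{-iq\cdot y}T_yh_j\Big)\,dq,
\]
and both arguments belong to $\cA$. Each type thus has seminorm at most $\|\widehat\kappa\|_\infty N_\lambda(\tau,\chi)^{1/2}$.
\end{proof}

\subsection{The averaging estimate}

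We need the following weak form of dispersion, proved in Appendix~\ref{app:disp}.

\begin{lemma}\label{lem:disp}
Let $G(t)=\max_{\xi'}\|e^{-itH}\delta_{\xi'}\|_{\ell^4}$. Then $\ell^{-1}\int_{-\ell}^\ell G(t)^4dt\to0$ as $\ell\to\infty$.
\end{lemma}

For $g\in\cA$ and a time window $[t_0,t_0+\ell]$, set
\[
\overline Z(g)=\frac1\ell\int_{t_0}^{t_0+\ell}\alpha_{t_0,t}\Big(Z_t\big(\cU(t,t_0)g\big)\Big)\,dt .
\]

\begin{proposition}\label{prop:key}
For every $C'$ and $\tau$,
\[
\limsup_{\ell\to\infty}\ \limsup_{\lambda\to0}\ \sup_{g\in\cA,\ t_0\le\tau/\lambda^2}\rho_{t_0}\big(\overline Z(g)^*\overline Z(g)\big)\le c\,v(\tau).
\]
\end{proposition}

It is essential that $c$ depends neither on $C'$ nor on $\tau$.

\begin{proof}
Write $\rho=\rho_{t_0}$. By Minkowski's inequality it suffices to treat one term \eqref{eq:cubic}, uniformly in $s\in[0,s_0]$, with $c\|\widehat\kappa\|_\infty^2$ in place of $c$. By \eqref{eq:window} and \eqref{eq:T}, we may take all Wick products with respect to $\rho$, at a cost $c'\lambda\ell$ in the seminorm $\rho(A^*A)^{1/2}$.

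We are then dealing with $\overline Z=\ell^{-1}\int Z^t\,dt$, where
\[
Z^t=\sum_x\zeta^t(x)\,T_xY^t,\qquad Y^t=\sum_y\kappa(-y)\,\wick{\psi(h_1^t)\psi(T_yh_2^t)\psi(T_yh_3^t)} .
\]
Here $\|\widehat{\zeta^t}\|_\infty\le1$, and $h_j^t$ is the image of a basis vector under $\cU(t_0,t)$ or $\cU(t_0,t-s)$. Since $\overline Z\,\overline Z^*\ge0$,
\begin{equation}\label{eq:anti}
\rho(\overline Z^*\overline Z)\le\frac1{\ell^2}\iint I(t,t')\,dt\,dt',\qquad I(t,t')=\rho\big(\{(Z^t)^*,Z^{t'}\}\big).
\end{equation}
By \eqref{eq:T}, $|I|\le c'$. Translation invariance gives
\[
I=\sum_z\Xi(z)\,\rho\big(\{(Y^t)^*,T_zY^{t'}\}\big),\qquad\Xi(z)=\sum_x\overline{\zeta^t(x)}\zeta^{t'}(x+z),
\]
and $\|\Xi\|_2\le1$ because $|\widehat\Xi|\le1$. Let $\vartheta=\vartheta(t,t')$ be the largest $\ell^4$ norm of the functions $z\mapsto\langle h_j^t,T_zh_l^{t'}\rangle$.

\emph{Step 1: single contractions.} Let $Y=\wick{\psi_1\psi_2\psi_3}$ with $\psi_j=\psi(f_j)$ and $f_j\in\cA$. Put $B_1=\wick{\psi_2\psi_3}$, $B_2=\wick{\psi_3\psi_1}$ and $B_3=\wick{\psi_1\psi_2}$. Then
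\[
\{\psi(b)^*,Y\}=\sum_j\langle b,f_j\rangle B_j .
\]
Let $Y'$ be a second such product, and set $D_l=\{Y^*,\psi'_l\}=\sum_j\langle f_j,f'_l\rangle B_j^*$. We have
\[
\{Y^*,\psi_1'\psi_2'\psi_3'\}=D_1\psi_2'\psi_3'-\psi_1'D_2\psi_3'+\psi_1'\psi_2'D_3 .
\]
Commuting $D_l$ through a field $\psi'_{l'}$ produces a second overlap. The linear terms of $Y'$ subtract the expectations of the remaining pairs. Hence
\begin{equation}\label{eq:single}
\Big\|\{Y^*,Y'\}-\sum_{j,l}\langle f_j,f'_l\rangle B_j^*B'_l\Big\|\le c\max_{j,l}|\langle f_j,f'_l\rangle|^2 .
\end{equation}
By Cauchy--Schwarz in $z$, these remainders contribute at most $c'\vartheta^2$ to $I$.

Let $(b_i)$ be the canonical basis of $\ell^2(\Z^d;\C^{2M})$, and let $\partial_iZ=\{\psi(b_i)^*,Z\}$. These operators have zero expectation in $\rho$. So the main terms in \eqref{eq:single} add up to the total mass of a measure:
\begin{equation}\label{eq:mass}
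|I-\mathfrak m(\BZ)|\le c'\vartheta^2,\qquad\mathfrak m=\sum_im_{\partial_iZ^t,\,\partial_iZ^{t'}} .
\end{equation}
We estimate $\mathfrak m$ in two ways.

\emph{Step 2: $\mathfrak m$ lives on a small set.} Expanding $Y^t$ and $Y^{t'}$ gives a finite sum
\[
\mathfrak m=\sum_r\widehat{w_r}\;m_{B_r,B'_r} .
\]
The number of terms and the norms of $B_r,B_r'$ are at most $c'$. Each $w_r(z)$ is a bounded multiple of $\Xi(z)\langle h_j^t,T_{z+z_r}h_l^{t'}\rangle$, with $|z_r|\le c'$. Thus $\|w_r\|_2\le c'\vartheta$. For $0<\delta<1$, define
\[
\chi=\min\Big(1,\ \delta^{-1}\sum_r|\widehat{w_r}|\Big).
\]
Then
\begin{equation}\label{eq:small}
\int\chi\le c'\vartheta/\delta,\qquad\Big|\int(1-\chi)\,d\mathfrak m\Big|\le c'\delta .
\end{equation}
Since $H$ has finite range, the overlaps decay rapidly in $z$, uniformly over a window of fixed length. So $\chi$ has a Lipschitz constant depending only on $C'$, $\ell$ and $\delta$.

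\emph{Step 3: the mass of that set.} We claim that
\begin{equation}\label{eq:large}
\sum_i|\partial_iZ^t|_{t_0,\chi}^2\le c\|\widehat\kappa\|_\infty^2N_\lambda(\tau,\chi).
\end{equation}
Drop the superscript $t$ and the subscript $t_0$, and use the notation of \eqref{eq:cubic}. The operator $\partial_iZ$ is a sum of three parts $\sum_x\langle b_i,T_xh_j\rangle A^j_x$. By orthonormality, the $j$-th part has square sum $\sum_x|A_x^j|_\chi^2$.

For $j=1$, we have $A^1_x=\zeta(x)\sum_y\kappa(x-y)\wick{\psi^2_y\psi^3_y}$. The square sum is at most $\|\zeta\|_2^2\|\widehat\kappa\|_\infty^2N_\lambda(\tau,\chi)$.

For $j=2$, we have $A^2_y=-\sum_x\zeta(x)\kappa(x-y)\wick{\psi^1_x\psi^3_y}$, so that
\[
T_{-y}A^2_y=-\int_\BZ\widehat\zeta(k)e^{ik\cdot y}\,\wick{\psi(h^{(k)})\psi^3_0}\,dk,\qquad h^{(k)}=\sum_x\kappa(x)e^{ik\cdot x}T_xh_1\in\|\widehat\kappa\|_\infty\cA .
\]
Translation invariance of $|\cdot|_\chi$ and Plancherel's identity in $y$ give the same bound. The case $j=3$ is identical, and \eqref{eq:large} follows. By Cauchy--Schwarz, the right-hand side of \eqref{eq:large} also bounds $|\int\chi\,d\mathfrak m|$.

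\emph{Step 4: conclusion.} Consider pairs $(t,t')$ with $\vartheta\le\delta^2$. Their weights $\chi$ belong to a precompact family with $\int\chi\le c'\delta$. By \eqref{eq:Lip}, $N_\lambda(\tau,\chi)\le v_{c'\delta}(\tau)+o(1)$ uniformly on this family as $\lambda\to0$. Combining \eqref{eq:mass}, \eqref{eq:small} and \eqref{eq:large},
\[
|I(t,t')|\le c\|\widehat\kappa\|_\infty^2\,v_{c'\delta}(\tau)+c'\delta+o(1).
\]

For fixed $\ell$, the propagators in the window differ in norm by $O(\lambda^2)$ from those generated by $H(t_0)$. The matrix elements of the latter differ from those of $e^{-itH}$ only by phases. Since $\|\cdot\|_4\le\|\cdot\|_2$,
\[
\vartheta(t,t')\le\max_{s'\in\{0,\pm s\}}G(t-t'+s')+O(\lambda^2).
\]
By Lemma~\ref{lem:disp}, the proportion of pairs with $\vartheta>\delta^2$ tends to zero when $\lambda\to0$ and then $\ell\to\infty$. For those pairs we use $|I|\le c'$. Insert these bounds in \eqref{eq:anti} and finally let $\delta\to0$.
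\end{proof}

\section{Propagation of chaos}\label{sec:chaos}

\begin{lemma}\label{lem:noise}
Let $B=(\psi(f)\psi(g))_w$ with $f,g\in\cA$. Then
\[
\Var_0(B)\le2\|w\|_2^2,\qquad|\rho_t(\mathcal C_t(B^*,B))|\le c\|w\|_2^2 .
\]
\end{lemma}

\begin{proof}
The kernel $\Theta=\sum_xw(x)\,T_xf\otimes T_xg$ of $B$ satisfies
\[
\|\Theta\|^2=\iint|\widehat w(k+k')|^2|\widehat f(k)|^2|\widehat g(k')|^2dk\,dk'\le\|w\|_2^2 .
\]
The state $\rho_0$ is quasi-free, and Wick's rule gives $\Var_0(B)\le2\|\Theta\|^2$.

The commutator $[\psi(b)^*,B]$ is a field, whose argument is the contraction of $b$ with the antisymmetrization of $\Theta$. Summing over an orthonormal basis of vectors $b$ gives
\[
\sum_\xi\|[\alpha_{t,t-s}(n_\xi),B]\|^2\le c\|\Theta\|^2
\]
for every $s$, including $s=0$. Now use \eqref{eq:carre} and Cauchy--Schwarz. The matrix $C'(s)$ has operator norm $\sup_q\|\widehat{C'}(q,s)\|$ on $\ell^2$, and its integral in $s$ is at most $\|C\|_*$.
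\end{proof}

\begin{proposition}\label{prop:chaos}
We have $v(\tau)=0$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
Let $\chi$ be a weight with $\int\chi\le\eta$. Taking Fej\'er means of $\sqrt\chi$, we approximate it uniformly by weights $|\widehat w|^2$, with $w$ finitely supported and $\|w\|_2^2\le\eta$. By \eqref{eq:Lip}, it suffices to use such weights in the definition of $v_\eta$. Lemma~\ref{lem:noise} then gives $v(0)=0$.

Suppose that $v(\tau_0)=0$, and let $\tau_0<\tau_1\le\tau_0+1$. Fix $w$ as above and put $\chi=|\widehat w|^2$. Let $t_1\in[\tau_0/\lambda^2,\tau_1/\lambda^2]$ and $f,g\in\cA$. Set
\[
f_t=\cU(t,t_1)f,\qquad g_t=\cU(t,t_1)g,\qquad B_t=(\psi(f_t)\psi(g_t))_w .
\]
Both $B_t$ and $B_t^*B_t$ are finite combinations of monomials. By \eqref{eq:master} and \eqref{eq:carre},
\begin{multline}\label{eq:var}
\Var_{t_1}(B_{t_1})\le N_\lambda(\tau_0,\chi)+c_w\|C-C'\|_*+o(1)\\
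+\lambda^2\operatorname{Re}\int_{\tau_0/\lambda^2}^{t_1}\Big(2\Cov_t(B_t,\cD_tB_t)+\rho_t\big(\mathcal C_t(B_t^*,B_t)\big)\Big)dt .
\end{multline}
Here $c_w$ depends on $w$ but not on $C'$. The error $o(1)$, as $\lambda\to0$, is uniform in $f$, $g$ and $t_1$.

The last integrand is at most $c\eta$, by Lemma~\ref{lem:noise}. In the covariance we insert Lemma~\ref{lem:structure}. The term $R$ contributes at most $cN_\lambda(\tau_1,\chi)$.

For the two cubic terms, cut the time interval into windows of length $\ell$. The integrand is bounded by \eqref{eq:T}, so an incomplete window contributes $o(1)$ to \eqref{eq:var}. On a complete window, \eqref{eq:window} gives
\[
\frac1\ell\int_{t_0}^{t_0+\ell}\Cov_t\big(B_t,(\psi(f_t)Z_t(g_t))_w\big)\,dt=\Cov_{t_0}\big(B_{t_0},(\psi(f_{t_0})\overline Z(g_{t_0}))_w\big)+O(\lambda\ell),
\]
with an implied constant depending on $w$ and $C'$. By Cauchy--Schwarz and \eqref{eq:T}, the covariance on the right is at most
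\[
\sqrt2\,N_\lambda(\tau_1,\chi)^{1/2}\,\rho_{t_0}\big(\overline Z(g_{t_0})^*\overline Z(g_{t_0})\big)^{1/2}
\]
in absolute value. The term with $f$ and $g$ exchanged is treated in the same way.

Take the supremum over $f,g,t_1$. Let $\lambda\to0$, and then $\ell\to\infty$ using Proposition~\ref{prop:key}. Since $v\le v_\eta$, we obtain
\[
\limsup_{\lambda\to0}N_\lambda(\tau_1,\chi)\le v_\eta(\tau_0)+c_w\|C-C'\|_*+c(\tau_1-\tau_0)\big(\eta+v_\eta(\tau_1)\big).
\]
Now let $C'\to C$, take the supremum over $w$, and let $\eta\to0$. This gives $v(\tau_1)\le c(\tau_1-\tau_0)v(\tau_1)$. Hence $v(\tau_1)=0$ whenever $\tau_1-\tau_0<\min(1,1/c)$. The length of this step is independent of $\tau_0$, and the result follows by induction.
\end{proof}

\section{The kinetic limit}\label{sec:limit}

We prove Theorem~\ref{thm:kinetic}. For a translation-invariant one-body operator $A$, write $\|A\|_{L^1}=\int\|A_k\|dk$. By duality, this norm is at most $M^2\sup|\langle g,Af\rangle|$, the supremum being over $f,g\in\ell^1$ with $|\widehat f|,|\widehat g|\le1$.

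\subsection{A closed equation for the density matrix}

Let $\omega_\gamma$ be the gauge-invariant quasi-free state with density matrix $\gamma$. The states $\omega_{\gamma_t}$ and $\rho_t$ agree on observables of degree at most two, and $\omega_{\gamma_t}(\psi(f)Z_t(g))=0$ by Wick's rule. So Lemma~\ref{lem:structure} gives
\[
(\rho_t-\omega_{\gamma_t})\big(\cD_t(\psi(f)\psi(g))\big)=\rho_t\big(\psi(f)Z_t(g)-\psi(g)Z_t(f)\big).
\]
Let $f$ and $g$ evolve with $\cU$, and average over windows as in Section~\ref{sec:chaos}. By \eqref{eq:window} and Propositions~\ref{prop:key} and~\ref{prop:chaos}, $\lambda^2$ times the time integral of the right-hand side tends to zero. The convergence is uniform in $f,g\in\cA$ and over subintervals of $[0,\tau_*/\lambda^2]$.

It remains to compute the quasi-free expectation. Wick's rule reads
\[
\omega_\gamma\big(d\Gamma(A)\,d\Gamma(B)\big)=\Tr(A\gamma)\Tr(B\gamma)+\Tr\big(A(1-\gamma)B\gamma\big).
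\]
It yields $\omega_\gamma(\cD_t(a^*(f)a(g)))=\langle g,(\mathcal J+\mathcal J^*+i[\gamma,V])f\rangle$, where
\begin{equation}\label{eq:J}
\mathcal J=\int_0^\infty\Big((1-\gamma)U_s\,\big[C'(s)^{\mathsf T}\circ(U_s^*\gamma)\big]-\big[C'(s)\circ((1-\gamma)U_s)\big]\,U_s^*\gamma\Big)ds .
\end{equation}
Here $U_s=\cU(t,t-s)$ and $\circ$ is the entrywise product of kernels. The Hartree potential $V$ is diagonal, with
\[
V_{(x,\mu)}=2\operatorname{Im}\int_0^\infty\sum_{\mu'}\widehat{C'}_{\mu\mu'}(0,s)\,(U_s^*\gamma U_s)_{(0,\mu'),(0,\mu')}\,ds .
\]
On the fibers,
\[
(C\circ A)_k=\int\widehat C(k-k')\circ A_{k'}\,dk',\qquad(C^{\mathsf T}\circ A)_k=\int\widehat C(k'-k)^{\mathsf T}\circ A_{k'}\,dk' .
\]

Let $\cQ_t(\gamma)$ denote $\mathcal J+\mathcal J^*+i[\gamma,V]$ with $C'$ replaced by $C$, and $U_s$ by $e^{-isH(t)}$. For $0\le\gamma\le1$, these replacements change the result by at most $c\|C-C'\|_*+c'\lambda^2$. The fiber formulas also show that, on this set of density matrices,
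\begin{equation}\label{eq:QLip}
\|\cQ_t(\gamma)\|\le c,\qquad\|\cQ_t(\gamma)-\cQ_t(\gamma')\|_{L^1}\le c\|\gamma-\gamma'\|_{L^1}.
\end{equation}
Integrate \eqref{eq:master}, let $\lambda\to0$, and then let $C'\to C$. We obtain
\begin{equation}\label{eq:closed}
\cU(0,t)\gamma_t\,\cU(t,0)=\gamma_0+\lambda^2\int_0^t\cU(0,t')\cQ_{t'}(\gamma_{t'})\,\cU(t',0)\,dt'+o(1)
\end{equation}
in $L^1$, uniformly for $t\le\tau_*/\lambda^2$.

\subsection{Removal of the interband terms}

Suppose that $\gamma_k=\sum_nF(n,k)P(n,k)$. We compute the diagonal element $\langle u(p),\cQ_0(\gamma)_ku(p)\rangle$. The commutator with $V$ does not contribute. With $y$ as in \eqref{eq:W}, the second term of \eqref{eq:J} and its adjoint give
\[
-\int_\cX F(1-F')\;2\operatorname{Re}\int_0^\infty e^{is(e(p)-e(p'))}\langle y,\widehat C(k-k',s)y\rangle\,ds\,dp'=-\int_\cX W(p,p')F(1-F')\,dp' .
\]
In the same way, the first term and its adjoint give $\int W(p',p)F'(1-F)\,dp'$. The diagonal element is therefore $Q(F)(p)$.

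Now let $F$ solve \eqref{eq:BB}. For $\tau=\lambda^2t$, define
\[
\widetilde\gamma_{t,k}=\sum_nF(\tau,n,k-E\tau)\,P(n,k-E\tau).
\]
We check that $\widetilde\gamma$ also satisfies \eqref{eq:closed}. By Assumption~\ref{ass:bands}, for almost every $k$ the path $k-E\tau$, $0\le\tau\le\tau_*$, avoids the closed set $\mathcal Z$. Fix such a $k$. The adiabatic theorem for simple eigenvalues \cite{Kato} gives
\[
\cU_k(t,0)\,u_n(0)=\exp\Big(-\frac i{\lambda^2}\int_0^\tau e(n,k-E\tau')\,d\tau'\Big)u_n(\tau)+O(\lambda^2),
\]
where $u_n(\tau)$ are the parallel-transported eigenvectors of $H_{k-E\tau}$.

Write \eqref{eq:closed} for $\widetilde\gamma$ in the basis $(u_n(0))$, using $\tau'=\lambda^2t'$ as integration variable. Up to $O(\lambda^2)$, the diagonal entries are the integrated form of \eqref{eq:BB}. Each off-diagonal integrand is a bounded function of $\tau'$, independent of $\lambda$, times $e^{i\theta(\tau')/\lambda^2}$ with $\theta'\ne0$. By the Riemann--Lebesgue lemma, its integral tends to zero, uniformly in $\tau$. Dominated convergence in $k$ then gives \eqref{eq:closed} for $\widetilde\gamma$.

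Subtracting the two equations and using \eqref{eq:QLip}, we find
\[
\|\gamma_t-\widetilde\gamma_t\|_{L^1}\le o(1)+c\lambda^2\int_0^t\|\gamma_{t'}-\widetilde\gamma_{t'}\|_{L^1}\,dt' .
\]
Gr\"onwall's lemma proves the first assertion of Theorem~\ref{thm:kinetic}. The second follows from $\Tr(\nabla H_k\,P(p))=\nabla e(p)$. \qed

\section{Ohm's law}\label{sec:ohm}

We prove Theorem~\ref{thm:ohm}. The argument is a quantitative version of the known $L^1$ contraction property of \eqref{eq:BB}; see \cite{MP}.

\subsection{The steady state}

Let $F_1,F_2$ take values in $[0,1]$, and put $U=F_1-F_2$ and $\overline F=(F_1+F_2)/2$. Then
\begin{equation}\label{eq:diff}
Q(F_1)-Q(F_2)=\int_\cX\big(A(p',p)U(p')-A(p,p')U(p)\big)\,dp',
\end{equation}
where
\[
A(p,p')=W(p,p')\big(1-\overline F(p')\big)+W(p',p)\overline F(p')\ \in\ [W_0(p,p'),\,\sup W].
\]
So the difference of two solutions satisfies a linear equation, whose propagator preserves positivity and mass.

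Let $W_0^{*j}$ be the $j$-th iterated kernel. By irreducibility, continuity and compactness, $\sum_{j=1}^{j_0}W_0^{*j}$ is bounded below by a positive constant for some $j_0$. For small $\delta>0$, this remains true for the infimum $W_\delta$ of $W_0$ over shifts of $k$ and $k'$ by at most $\delta$.

Take $\tau_1=\delta/(1+|E|)$ and use coordinates moving along the characteristics. During a time $\tau_1$, the rates $A$ are at least $W_\delta$. Iterating Duhamel's formula shows that the propagator over this time dominates the kernel
\[
e^{-c\tau_1}\sum_{j=1}^{j_0}\frac{\tau_1^j}{j!}W_\delta^{*j},
\]
which is bounded below. The propagator is therefore a strict contraction on the functions of mean zero in $L^1$, uniformly for bounded $E$.

Thus the flow of \eqref{eq:BB} at time $\tau_1$ is a strict contraction of the complete metric space $\{0\le F\le1,\ \int F=\varrho\}\subset L^1$. Its unique fixed point $F_E$ is fixed by the whole flow and attracts it exponentially fast. Together with Theorem~\ref{thm:kinetic}, this proves assertion~1. Testing $-E\cdot\nabla F_E=Q(F_E)$ against the Lipschitz function $e$ proves assertion~3.

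\subsection{Linear response}

We have
\[
\langle\phi,\mathcal L\phi\rangle=\frac12\iint\mathcal K(p,p')\,|\phi(p)-\phi(p')|^2\,dp\,dp',
\]
and $\mathcal K$ is bounded below by a positive multiple of $W_0$. By irreducibility, the kernel of $\mathcal L$ consists of the constants. Moreover $\mathcal L$ is the sum of a multiplication operator with a positive lower bound and a Hilbert--Schmidt operator. Hence it is boundedly invertible on the complement of the constants. The functions $\nu\,\partial_ie=-\beta^{-1}\partial_iF_\beta$ lie in this complement.

The symmetry of $\mathcal K$ gives $Q(F_\beta)=0$. The state $F_\beta$ carries no current, because $F_\beta\nabla e$ is a gradient. For $|E|\le1$, the difference $U=F_E-F_\beta$ has mean zero and solves
\begin{equation}\label{eq:U}
-E\cdot\nabla U=Q(F_E)-Q(F_\beta)+E\cdot\nabla F_\beta .
\end{equation}
This is a stationary version of the linear equation above, with a source of mean zero and size $O(|E|)$. The contraction property gives $\|U\|_1=O(|E|)$. The loss rate $\int A(p,p')dp'$ in \eqref{eq:diff} is bounded below, so integration along the characteristics gives $\|U\|_\infty=O(|E|)$.

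When $\overline F=F_\beta$, one has $A(p,p')\nu(p)=\mathcal K(p,p')$. Therefore
\[
Q(F_E)-Q(F_\beta)=-\mathcal L(U/\nu)+O(|E|^2)\quad\text{in }L^\infty .
\]
Let $E\to0$ along a sequence such that $E/|E|\to E_0$ and $U/|E|$ converges weakly-$*$ in $L^\infty$, to $\nu\phi$ say. Divide \eqref{eq:U} by $|E|$. The left-hand side tends to zero in the sense of distributions, so
\[
\mathcal L\phi=-\beta\nu\,E_0\cdot\nabla e .
\]
Consequently $J(E)/|E|\to-\int\nu\phi\,\nabla e\,dp=\sigma E_0$. Every sequence $E\to0$ has such a subsequence, which proves \eqref{eq:ohm}. The symmetry and positivity of $\sigma$ follow from those of $\mathcal L^{-1}$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:disp}}\label{app:disp}

Expand a matrix element of $e^{-itH}$ in Bloch eigenvectors. The fourth power of its $\ell^4$ norm is a finite sum of integrals over $(k_1,k_2,k_3)\in\BZ^3$. Each integrand is a bounded function, independent of $t$, times $e^{-it\Phi}$, where
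\[
\Phi=e(n_1,k_1)+e(n_2,k_2)-e(n_3,k_3)-e(n_4,k_1+k_2-k_3).
\]
By dominated convergence, the time average tends to zero provided that $\{\Phi=0\}$ is a null set.

The bands are analytic outside the closed null set $\mathcal Z$. If $\{\Phi=0\}$ had positive measure, $\Phi$ would thus vanish on an open set on which its four terms are analytic. Differentiating once in $k_1$ and once in $k_2$ shows that the Hessian of $e(n_4,\cdot)$ vanishes on an open set. There $e(n_4,k)=a\cdot k+b$. By analyticity, $\det(H_k-a\cdot k-b)=0$ for all $k\in\R^d$. Since $H_k$ is bounded, $a=0$. Then $b$ is an eigenvalue of $H$, contrary to Assumption~\ref{ass:bands}. \qed

\begin{thebibliography}{99}\small
\bibitem{AW} H. Araki and E. J. Woods, Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas, J. Math. Phys. 4 (1963).
\bibitem{BES} J. Bellissard, A. van Elst and H. Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, J. Math. Phys. 35 (1994).
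\bibitem{BCEP} D. Benedetto, F. Castella, R. Esposito and M. Pulvirenti, Some considerations on the derivation of the nonlinear quantum Boltzmann equation, J. Stat. Phys. 116 (2004).
\bibitem{Bloch} F. Bloch, \"Uber die Quantenmechanik der Elektronen in Kristallgittern, Z. Phys. 52 (1929).
\bibitem{CFLS} E. Canc\`es, C. Fermanian Kammerer, A. Levitt and S. Siraj-Dine, Coherent electronic transport in periodic crystals, arXiv:2002.01990.
\bibitem{Davies} E. B. Davies, Markovian master equations, Comm. Math. Phys. 39 (1974).
\bibitem{DH} Y. Deng and Z. Hani, Long time justification of wave turbulence theory, preprint (2023).
\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, preprint (2024).
\bibitem{DEF} W. De Roeck, A. Elgart and M. Fraas, Derivation of Kubo's formula for disordered systems at zero temperature, arXiv:2203.03786.
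\bibitem{DFS} W. De Roeck, J. Fr\"ohlich and K. Schnelli, Quantum diffusion with drift and the Einstein relation I, II, J. Math. Phys. 55 (2014).
\bibitem{Erdos} L. Erd\H os, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002).
\bibitem{ESY} L. Erd\H os, M. Salmhofer and H.-T. Yau, On the quantum Boltzmann equation, J. Stat. Phys. 116 (2004).
\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Gluza} M. Gluza, C. Krumnow, M. Friesdorf, C. Gogolin and J. Eisert, Equilibration via Gaussification in fermionic lattice systems, Phys. Rev. Lett. 117 (2016).
\bibitem{Kato} T. Kato, On the adiabatic theorem of quantum mechanics, J. Phys. Soc. Japan 5 (1950).
\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
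\bibitem{LR} O. E. Lanford and D. W. Robinson, Approach to equilibrium of free quantum systems, Comm. Math. Phys. 24 (1972).
\bibitem{LLR} F. Lange, Z. Lenar\v ci\v c and A. Rosch, Time-dependent generalized Gibbs ensembles in open quantum systems, Phys. Rev. B 97 (2018).
\bibitem{LS} J. Lukkarinen and H. Spohn, Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids, J. Stat. Phys. 134 (2009).
\bibitem{MP} A. Mellet and B. Perthame, $L^1$ contraction property for a Boltzmann equation with Pauli statistics, C. R. Math. Acad. Sci. Paris 335 (2002).
\bibitem{Teufel} S. Teufel, Non-equilibrium almost-stationary states and linear response for gapped quantum systems, arXiv:1708.03581.
\bibitem{WMMMT} M. Wesle, G. Marcelli, T. Miyao, D. Monaco and S. Teufel, Near linearity of the macroscopic Hall current response in infinitely extended gapped fermion systems, arXiv:2411.06967.
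\bibitem{Ziman} J. M. Ziman, \emph{Electrons and Phonons}, Oxford University Press, 1960.
\end{thebibliography}

\end{document}
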